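\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}\newcommand{\cE}{\mathcal E}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Res}{\operatorname{Res}}\newcommand{\var}{\operatorname{var}}

\newtheorem{theoi}{Theorem}\renewcommand{\thetheoi}{\Alph{theoi}}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem*{nota}{Notation}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Saturation at a Regular Weight\\ for the Groups of Type $E$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\lambda,\mu,\nu$ be dominant weights of a complex simple Lie algebra of type $E$, whose sum is in the root lattice. Assume that they lie in the tensor cone and that $\nu$ is regular; nothing more is asked of $\lambda$ and $\mu$. In types $E_6$ and $E_7$ we prove that $V_\lambda\otimes V_\mu\otimes V_\nu$ has a nonzero invariant, as the saturation conjecture of Kapovich and Millson predicts. In type $E_8$ we obtain an invariant after dilation by any integer $d\geq2$.

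The main step attaches to a missing invariant a family of differential equations whose solutions are polynomial in a spectral parameter.
\end{abstract}

\section{Introduction}

Let $\fg$ be a complex semisimple Lie algebra with root lattice $Q$. A triple $(\lambda,\mu,\nu)$ of dominant weights is {\it effective} if $V_\lambda\otimes V_\mu\otimes V_\nu$ has a nonzero invariant. The effective triples form a semigroup, which spans the {\it tensor cone}. Belkale and Kumar \cite{BK} gave inequalities for this cone, and Ressayre \cite{R} parametrized its faces in the strictly dominant chamber. These results tell us when some multiple of a triple is effective. We are interested in the triple itself.

Call a triple of dominant weights {\it admissible} if it lies in the tensor cone and $\lambda+\mu+\nu\in Q$. Kapovich and Millson conjectured that admissible triples are effective when $\fg$ is simply laced (see \cite{KKM}). This is a theorem of Knutson and Tao in type $A$ \cite{KT}. It was proved for $D_4$ in \cite{KKM}, for $D_5$ and $D_6$ in \cite{Ki}, and for all $D_n$ in the recent preprint \cite{OAI}. In types $E_6$, $E_7$ and $E_8$, the theorem of \cite{KM} makes an admissible triple effective after dilation by $36$, $144$ and $3600$ respectively.

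\begin{theoi}\label{th:A}
In types $E_6$ and $E_7$, every admissible triple with one regular weight is effective.
\end{theoi}

Thus, for arbitrary $\lambda$ and $\mu$, the Belkale--Kumar inequalities and the congruence modulo $Q$ determine exactly which regular highest weights occur in $V_\lambda\otimes V_\mu$. The statement is special to the simply laced case. For ${\rm SO}_5$, the triple $((2,0),(2,0),(2,1))$ is admissible and has a regular weight, but is not effective.

\begin{theoi}\label{th:B}
In type $E_8$, if $(\lambda,\mu,\nu)$ is admissible and has one regular weight, then $(d\lambda,d\mu,d\nu)$ is effective for every integer $d\geq2$.
\end{theoi}

We do not prove the whole conjecture. Triples of three singular weights are not treated, and in type $E_8$ we miss $d=1$. The remark in Section~\ref{sec:end} locates the remaining difficulty for $E_8$.

Let us describe the proof and its sources. A point of the tensor cone is represented by a billiard path. These are the Hecke paths of \cite{KM}, in the unfolded form used in \cite{OAI}. We take two ideas from the latter paper: maximize a functional to obtain a path whose reflections are independent, then add one reflection and deform by moves of rank two. The obstruction to integrality lies in a cyclic group of order $m\leq6$. The deformation removes it when only $m=2$ occurs, but fails for $m\geq3$.

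For $m\geq3$ we use bundles on $\PP^1$. A triple is effective if and only if a certain modification of the trivial bundle is again trivial (Proposition~\ref{prop:triv}). The use of theta functions to produce invariants is familiar, see \cite{Be,Fa}. When the triple is not effective and $\nu$ is regular, we obtain a two-dimensional space of directions in which a connection can be moved along straight lines without acquiring monodromy (Proposition~\ref{prop:flow}). We show that this is impossible for five root subsystems, which include all those of index $m\geq3$ that we meet in $E_6$ and $E_7$. This step is in the spirit of the WKB arguments for families of connections, as in \cite{DS}.

\medskip\noindent{\bf Convention.}
The root system $\Phi$ is simply laced, of rank $r$, with $N$ positive roots, Weyl group $W$ and $(\alpha,\alpha)=2$. The group $G$ is adjoint, so that weights are cocharacters of its maximal torus. A {\it subsystem} $\Psi$ is the intersection of $\Phi$ with a subgroup of $Q$. A triple of vectors is said to be effective for $\Psi$, or in the cone of $\Psi$, if this holds for the dominant conjugates of their projections to the span of $\Psi$.

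\section{Invariants and bundles on the line}

In this section $\lambda,\mu,\nu$ are dominant weights with sum in $Q$.

\subsection{The bundle of a triple of flags}

A cocharacter $\gamma$ of $G$ defines a grading $\fg=\bigoplus\fg_k$ and a filtration $(\fg_{\geq k})$. Let $X$ be the product of the three flag varieties of filtrations of types $\lambda,\mu,\nu$. For $F\in X$, let $E(F)$ be the $G$-bundle on $\PP^1$ obtained by modifying the trivial bundle at $1,0,\infty$ along the three filtrations. Near such a point, with local coordinate $w$, the sections of $\ad E(F)$ are
\begin{equation}\label{eq:lattice}
\textstyle\bigoplus_k w^{-k}\fg_k\otimes\cO .
\end{equation}
Every $G$-bundle on $\PP^1$ comes from a dominant cocharacter, its {\it type}. The type of $E(F)$ lies in $Q$. When $\Phi$ is irreducible, the smallest nonzero such type is the highest root $\theta$. It is open among the nontrivial ones.

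Put $\eta=-w_0\nu-\lambda$. Let $\mathbb V$ be the level one module of the affine algebra attached to $\mu+Q$, in its lattice realization \cite{FK}, with extremal vectors $e^\gamma$ for $\gamma\in\mu+Q$. We write $\xi(n)$ for $\xi\otimes z^n$. The vector $e^\mu$ generates a copy of $V_\mu$ under $\fg$. Define a linear form on $\mathbb V$ by
$$\tau(v)=\text{the coefficient of $e^\eta$ in }(1-z)^\lambda v .$$

A general $F$ is conjugate to the triple given by $\lambda$, $g\mu g^{-1}$ and $w_0\nu$, for some $g\in G$. After the gauge transformation $(1-z)^\lambda$, the bundle $E(F)$ is given by the point $(1-z)^\lambda gz^{-\mu}$ of the affine Grassmannian, modulo the group $z^{-\eta}G[z^{-1}]z^{\eta}$. The component containing this point embeds in $\PP(\mathbb V)$, with $z^{-\gamma}\mapsto[e^\gamma]$. The orbit of the trivial bundle is the locus where the coordinate of $e^\eta$ is nonzero (see \cite{Fa,Ku}). Hence
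\begin{equation}\label{eq:tau}
E(F)\text{ is trivial}\iff\tau(ge^\mu)\neq0 .
\end{equation}
Along the orbit of type $\theta$, which has codimension one, this coordinate has a nonzero differential. It suffices to see this at $e^{\eta+\theta}$, which an affine root vector sends to $e^\eta$.

\subsection{The linear form $\tau$}

\begin{lemma}\label{lem:tau}
\begin{enumerate}
\item The triple is effective if and only if $\tau$ is nonzero on $V_\mu$.
\item If the triple is not effective and $\nu$ is regular, then $\tau(\xi(1)v)=0$ for all $\xi\in\fg$ and $v\in V_\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\lambda_i=(\lambda,\alpha_i)$, and similarly for other weights. Let $f_i$ be the negative Chevalley generators, and put $\tau'(v)=\tau(\rho(1)v)$.

{\it Step 1.} The invariants of the triple correspond to the linear forms on the weight space $\eta$ of $V_\mu$ which kill every $f_i^{\lambda_i+1}V_\mu$ \cite[Theorem 3.7]{Ku2}. We claim that $\tau$ is such a form, and that so is $\tau'$ if $\nu$ is regular.

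Fix $i$ and put $k=\lambda_i$. Let $u$ be the coordinate of $e^\eta$, composed with $\rho(1)$ in the case of $\tau'$. The coordinate kills the image of $f_i(n)$ for $n\leq\eta_i$. We have $\eta_i\geq-k$, and $\eta_i\geq1-k$ if $\nu$ is regular. So in both cases $u\circ f_i(n)=0$ for $n\leq-k$. Put $f_i[x]=\sum f_i(n)x^{-n-1}$. For $v\in V_\mu$,
$$R=u\big(f_i[x_0]\cdots f_i[x_k]\,(1-z)^\lambda v\big)$$
is then a Laurent polynomial of degree at most $k-2$ in each variable. By the vertex operator formula it is divisible by $\prod_{a<b}(x_a-x_b)^2$. The value of our form on $f_i^{k+1}v$ is the residue of $R\prod(1-x_a)^{-k}$ at $0$ in all variables. There is no residue at infinity, so up to sign it is the residue at $(1,\dots,1)$. This vanishes, because $R$ has order at least $k(k+1)>(k-1)(k+1)$ there. The claim follows.

{\it Step 2.} If $\alpha_{i_1}+\dots+\alpha_{i_p}=\mu-\eta$, the same formula gives
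\begin{multline}\label{eq:ct}
\tau\big(f_{i_p}(n_p)\cdots f_{i_1}(n_1)e^\mu\big)\\
=\pm\Res\prod_a x_a^{n_a-\mu_{i_a}}(1-x_a)^{-\lambda_{i_a}}\prod_{a<b}(x_b-x_a)^{(\alpha_{i_a},\alpha_{i_b})},
\end{multline}
expanded in the region $|x_1|<\dots<|x_p|<1$. We interpret this as an intersection number.

Let $I=\bigoplus I_i$ be the injective module over the preprojective algebra whose socle has dimensions $(\mu_i)$. Nakajima's Lagrangian variety $L(\beta)$ is projective and equidimensional, and its points are the submodules of $I$ of dimension vector $\beta$. Let $\cV=\bigoplus\cV_i$ be the tautological subbundle. Let $K_i$ be the cokernel of the injection $\cV_i\to\cO^{\mu_i}\oplus\bigoplus_{j\sim i}\cV_j$. The Hecke correspondence from $L(\beta)$ to $L(\beta+\alpha_i)$ is the zero locus in $\PP(K_i)$ of the map $\cO(-1)\to\cV_i$. Let $F_i(n)$ be the operator on cycles given by the localized Euler class of this section, multiplied by $x^n$, where $x=c_1(\cO(1))$. The $F_i(0)$ are Nakajima's lowering operators up to sign. So their monomials, applied to the point $L(0)$, span the cycles of top dimension \cite[\S5 and Theorem 10.2]{Na}.

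The class $x$ is the new Chern root of $\cV_i^*$. Write $y$ for the old Chern roots. By the projective bundle formula, a polynomial $P(x)$ times the Euler class pushes forward to the coefficient of $x^{-1}$, for large $x$, in
$$P(x)\,x^{-\mu_i}\prod_{y\in\cV_i^*}(x-y)^2\prod_{j\sim i}\prod_{y\in\cV_j^*}(x-y)^{-1}.$$
On $L=L(\mu-\eta)$, put $\cE=\cO\oplus\bigoplus\cV_i^{\lambda_i}$ and $s=1/c(\cE)$. By iteration, \eqref{eq:ct} is up to sign the integral of $s$ over $F_{i_p}(n_p)\cdots F_{i_1}(n_1)[L(0)]$, a cycle of dimension $\dim L-\sum n_a$. For $\tau'$, replace $s$ by $c_1(\cV^*)s$.

{\it Step 3.} Consider the evaluation map ${\rm ev}:\PP(\cE)\to\PP(\CC\oplus\bigoplus I_i^{\lambda_i})$ and the pullback $\zeta$ of the hyperplane class. For a subvariety $Z$ of $L$, the number $\int_Zs$ is the top power of $\zeta$ on $\PP(\cE|_Z)$. It is nonzero exactly when ${\rm ev}$ is generically finite there.

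The components of the $L(\beta)$ form the crystal of $V_\mu$, and $\varepsilon_i$ is the dimension at $i$ of the top of a general module \cite{Sa}. If the triple is effective, the tensor product rule gives a component $Z$ of $L$ with $\varepsilon_i\leq\lambda_i$ for all $i$. A general module in $Z$ is then generated by $\lambda_i$ general vectors at each vertex $i$. So ${\rm ev}$ is generically injective over $Z$, and $\int_Zs\neq0$. By Step 2, $\tau$ is nonzero on $V_\mu$. Step 1 gives the converse.

In the situation of the second assertion, $\tau$ and $\tau'$ vanish on $V_\mu$ by Step 1. With $e=\dim\PP(\cE)$, this gives $\zeta^{e-1}(\zeta+c_1(\cV^*))=0$ on every component. The class $\zeta+c_1(\cV^*)$ is ample, so the image of ${\rm ev}$ has dimension at most $e-2$. Hence $s$ has integral zero on all cycles of dimension $\dim L-1$. Thus \eqref{eq:ct} vanishes when the $n_a$ are nonnegative with sum $1$. The vectors $\xi(1)v$ are combinations of such monomials.
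\end{proof}

Together with \eqref{eq:tau}, this proves:

\begin{prop}\label{prop:triv}
The triple is effective if and only if $E(F)$ is trivial for some $F\in X$, and then for general $F$.
\end{prop}

\subsection{Subsystems}

The next lemma is the PRV theorem (see \cite{Ku2}) when $\Psi$ is empty.

\begin{lemma}\label{lem:sub}
Let $\Psi$ be a subsystem and $(a,b,c)\in W\lambda\times W\mu\times W\nu$. If $a+b+c\in\ZZ\Psi$ and $(a,b,c)$ is effective for $\Psi$, then $(\lambda,\mu,\nu)$ is effective.
\end{lemma}

\begin{proof}
Let $H\subset G$ be the connected subgroup of maximal rank with roots $\Psi$. Let $F$ be given by general $H$-conjugates of $a,b,c$. Then $E(F)$ comes from an $H$-bundle, whose type lies in $a+b+c+\ZZ\Psi=\ZZ\Psi$. By Proposition~\ref{prop:triv} for $\Psi$, this type is orthogonal to $\Psi$. So it is zero, and Proposition~\ref{prop:triv} applies to $\Phi$.
\end{proof}

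\section{The differential equations of a missing invariant}

\subsection{Tame curves}

\begin{defin}
A holomorphic map $x$ from a disc to $\fg$ is {\it tame} if the solution $Y(z,t)\in G$ of
$$\partial_zY=t\,x(z)\,Y,\qquad Y(z_0,t)=1,$$
is a polynomial in $t$ in the adjoint representation.
\end{defin}

If $E(F)$ has type $\theta$, then ${\rm H}^0(\PP^1,\ad E(F)\otimes\Omega^1)$ is a line. In the given trivialization outside $\{0,1,\infty\}$, a generator is a rational form $\varphi_F=x_F(z)\,dz$ with values in $\fg$.

\begin{prop}\label{prop:flow}
Assume that $\Phi$ is irreducible, that $\lambda+\mu+\nu\in Q$, that $\nu$ is regular and that the triple is not effective. If $E(F)$ has type $\theta$, then $fx_F$ is tame for every polynomial $f$ of degree at most one.
\end{prop}

\begin{proof}
No $E(F)$ is trivial, so the set $X^\circ$ where the type is $\theta$ is open in $X$. Take $F$ general in $X^\circ$, and move the modification at $0$ to first order by $\xi$ or by $z\xi$, with $\xi\in\fg$. By Lemma~\ref{lem:tau}, the coordinate of $e^\eta$ has derivative zero. The motion is therefore tangent to the orbit of type $\theta$, and its class in ${\rm H}^1(\ad E(F))$ vanishes. Pairing with $\varphi_F$, we get $\Res_0\varphi_F=\Res_0z\varphi_F=0$. Exchanging $\lambda$ and $\mu$ gives the same at $1$. By continuity, $f\varphi_F$ has a rational primitive for every $F\in X^\circ$.

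As a form with values in $\ad E(F)$, $f\varphi_F$ has at most a simple pole, at $\infty$. Integrate it term by term in \eqref{eq:lattice}. We see that near each of the three points, a primitive is the sum of a constant element of $\fg$ and of a local section of $\ad E(F)$.

Fix $F_0\in X^\circ$. Let $\mathcal X$ be the manifold of pairs $(F,M)$, where $F\in X^\circ$ and $M:E(F_0)\to E(F)$ is an isomorphism. We view $M$ as a map $\CC\setminus\{0,1\}\to G$. Let $\psi$ be the primitive of $f\Ad(M)\varphi_{F_0}$ which vanishes at $z_0$. Move $M$ by $\psi$, and move the three flags by the three constants just found. This defines a holomorphic vector field on $\mathcal X$. Along its integral curve $(F_t,M_t)$ through $(F_0,1)$ we have
$$\partial_t(M_t^{-1}dM_t)=\Ad(M_t^{-1})\,d\psi=f\varphi_{F_0}.$$
Hence $Y=M_{-t}^{-1}$ is the solution attached to $fx_{F_0}$, for small $t$. It is rational in $z$, with poles of bounded order at $0,1,\infty$ only. Since $Y$ is entire in $t$, this holds for all $t$. Thus $Y$ is the unique solution of a finite linear system whose coefficients are polynomial in $t$. It is rational and entire in $t$, hence polynomial.
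\end{proof}

\subsection{Five subsystems}\label{sec:five}

Deleting a node of mark $m$ from the extended Dynkin diagram gives a subsystem $\Psi$ with $Q/\ZZ\Psi\simeq\ZZ/m$. This group grades $\fg$, and the part $\fh$ of degree zero has roots $\Psi$. Choose any generator of the group, and let $\fg^1$ be the part of that degree. We call $\Psi$ {\it special} in the following cases.
$$
\begin{array}{c|c|c|c}
\Phi&m&\Psi&\fg^1\\\hline
E_6&3&3A_2&\CC^3\otimes\CC^3\otimes\CC^3\\
E_7&3&A_2+A_5&\CC^3\otimes\Lambda^2\CC^6\\
E_7&4&A_1+2A_3&\CC^2\otimes\CC^4\otimes\CC^4\\
E_8&5&2A_4&\CC^5\otimes\Lambda^2\CC^5\\
E_8&6&A_1+A_2+A_5&\CC^2\otimes\CC^3\otimes\CC^6
\end{array}
$$
So $\fh=\bigoplus\mathfrak{sl}(V_i)$ and $\fg^1=\bigotimes\Lambda^{k_i}V_i$, where each $V_i$ is the standard module or its dual. In this section a prime denotes the derivative in $z$. For a family $S(z)$ of subspaces, $S'$ is spanned by the derivatives of its sections.

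\begin{lemma}\label{lem:filt}
Let $\Psi$ be special. Let $x$ be a tame map such that $x(z)$ spans $\bigotimes\Lambda^{k_i}U_i(z)$, where $U_i(z)\subset V_i$ has dimension $k_i$. On a smaller disc, there are an index $i$ and a holomorphic family $S(z)\subset V_i$ with
\begin{equation}\label{eq:S}
\frac{\dim(S\cap U_i)}{k_i}>\frac{\dim S}{\dim V_i},\qquad S'\subset S+U_i,\qquad(S\cap U_i)'\subset S .
\end{equation}
\end{lemma}

\begin{proof}
The solution $Y(z,\cdot)$ defines a point $p(z)$ of $G((t^{-1}))/G[[t^{-1}]]$. On a smaller disc it stays in one orbit of $G[[t^{-1}]]$. This orbit maps to a flag variety, so we obtain a filtration $\fg_{\geq n}(z)$. The Lie algebra of the stabilizer of $p(z)$ is $\Ad(g)\sum_nt^n\fg_{\geq n}(z)$, for some $g=1+\xi/t+\cdots$.

The velocity of $p(z)$ is given by the action of $tx$. It is tangent to the orbit, so it is also given by some $A+A_1/t+\cdots$ in $\fg[[t^{-1}]]$. Then $A$ gives the velocity of the filtration. The difference of these two elements is in the stabilizer. Apply $\Ad(g^{-1})$ and take the coefficients of $t$ and $1$:
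$$x\in\fg_{\geq1},\qquad A\in[x,\xi]+\fg_{\geq0}.$$

The grading by $\ZZ/m$ is defined by an element $\sigma\in G$. Conjugating $Y$ by $\sigma$ amounts to multiplying $t$ by a root of unity, which does not change the filtration. So $\sigma$ fixes the filtration. The filtration thus comes from a cocharacter of the group of $\fh$, and induces a rational filtration of trace zero on each $V_i$. Taking parts of degree zero, we may also assume that $A\in\fh\cap[x,\fg]$.

Now $A$ is orthogonal to the annihilator of $x$ in $\fh$. So it preserves $U_i$, and acts by scalars on $U_i$ and on $V_i/U_i$. Every step $S$ of the filtration of $V_i$ therefore satisfies the two inclusions in \eqref{eq:S}. Finally $x$ has positive degree, so some $\Lambda^{k_i}U_i$ has positive degree. Summation by parts gives a step which satisfies the inequality.
\end{proof}

\begin{lemma}\label{lem:A}
Let $\lambda,\mu,\nu$ be dominant weights of ${\rm GL}_n$ whose entries have total sum $k$, with $0<k<n$. Assume that $\nu$ is regular and that the triple is in the cone of $A_{n-1}$. For general $F$, the vector bundle $E(F)$ is $\cO(1)^k\oplus\cO^{n-k}$. Moreover, let $U(z)\subset\CC^n$ be the fibre of $\cO(1)^k$. For each fixed subspace $C\subset\CC^n$ and general $z$,
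\begin{equation}\label{eq:C}
\dim(U(z)\cap C)/k\leq\dim C/n .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta$ be the set of $q\in[0,1]^n$ such that $\lambda,\mu,\nu-q$ are the spectra of Hermitian matrices with sum zero. Since $\nu-q$ is dominant, $\Delta$ is a slice of the tensor cone \cite{Fu}. It is convex and contains $(k/n,\dots,k/n)$.

Its extreme points are integral. Indeed, split the three matrices into irreducible blocks. In an irreducible block, the sum map on the first two orbits is a submersion onto the matrices of given trace. So the third spectrum can be moved freely with fixed trace. At an extreme point, each block therefore contains at most one nonintegral $q_j$. Taking its trace shows that it contains none.

Let $q$ be an extreme point, and $J$ its support, of size $k$. Choose a basis $(e_j)$ adapted to the flag at $\infty$, so that the $w^{-\nu_j}e_j$ form a local frame of $E(F)$. The bundle attached to $(\lambda,\mu,\nu-q)$ is the kernel of the map $E(F)\to\CC^J$ given by the coordinates in $J$ at $\infty$. It is trivial by \cite{KT} and Proposition~\ref{prop:triv}. This gives the splitting type of $E(F)$, and shows that $U(\infty)$ maps isomorphically to $\CC^J$.

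The $\nu_j$ are distinct. So the subbundle defined by $C$ has as fibre at $\infty$ a coordinate subspace $\CC^K$, with $|K|=\dim C$. Hence $\dim(U(z)\cap C)\leq|J\cap K|$ for general $z$. To conclude, write $(k/n,\dots,k/n)$ as an average of extreme points.
\end{proof}

\begin{prop}\label{prop:special}
Let $\nu$ be regular and $\Psi$ special. Assume that some $(a,b,c)\in W\lambda\times W\mu\times W\nu$ lies in the cone of $\Psi$, and that $a+b+c$ is an element of $Q$ which generates $Q/\ZZ\Psi$. Then $(\lambda,\mu,\nu)$ is effective.
\end{prop}

\begin{proof}
Suppose not. Define $\fg^1$ by the generator $a+b+c$. Let $F$ be given by general conjugates of $a,b,c$ under the group of $\fh$. Apply Lemma~\ref{lem:A} to each $V_i$, with $k=k_i$. The type of $E(F)$ is then conjugate to the highest weight of $\fg^1$, which is a root. So this type is $\theta$, and $x=x_F$ spans $\bigotimes\Lambda^{k_i}U_i$. By Proposition~\ref{prop:flow}, $x$ is tame. Let $S\subset V_i$ be given by Lemma~\ref{lem:filt}.

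By \eqref{eq:C}, $S$ is not constant. So it does not contain $U_i$, by the first inclusion in \eqref{eq:S}. It follows that $k_i=2$, that $S\cap U_i$ is a line $\langle v\rangle$, and that $\dim S\leq2$. This line is not constant, again by \eqref{eq:C}. Hence $S=\langle v,v'\rangle$ and $v''\notin S$. Since $v''\in S+U_i$, we have $U_i=\langle v,v''+gv'\rangle$ for a function $g$. Rescaling $v$, we may assume that $g=0$. Thus
$$x=s\otimes p',\qquad p=v\wedge v',$$
where $s$ is a curve in the first factor of $\fg^1$. By \eqref{eq:C}, neither $s$ nor $v$ lies in a fixed hyperplane.

Let $f=z-z_1$ with $z_1\in\CC$, and put $\psi=fs\otimes p$. This is a root vector for a suitable torus. It commutes with $s'\otimes p$ and $s\otimes p'$, since the corresponding roots make acute angles with its own. Multiply the solution attached to $fx$ by $\exp(-t\psi)$. This shows that $fx-\psi'=-(fs)'\otimes p$ is tame. Apply Lemma~\ref{lem:filt} to it, and call the resulting family $T$.

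Suppose that $T$ lies in $V_i$. It cannot contain $S=\langle v,v'\rangle$, for it would be constant. So $T\cap S$ is a line $\langle u\rangle$, and $\dim T\leq2$. If this line were constant, $v$ would lie in a fixed plane. Hence $T=\langle u,u'\rangle$, and $T+S=\langle v,v',v''\rangle$. This space is stable under differentiation by \eqref{eq:S}, which is absurd since $\dim V_i\geq5$.

So $T$ lies in the first factor. It is proper and contains $(fs)'$, hence it is constant. Some nonzero linear form is therefore constant on $fs$, and this constant is not zero. In other words, $1/(z-z_1)$ is a linear combination of the coordinates of $s$. This holds for every $z_1$, while these coordinates span a space of finite dimension. We have reached a contradiction.
\end{proof}

\section{Paths}

From now on $\nu$ is a regular dominant weight.

\subsection{Definitions}

\begin{defin}
A {\it weak path} for $(\lambda,\mu,\nu)$ consists of a point $a\in W\lambda$, velocities $v_0,\dots,v_n\in W\nu$ and times $0\leq t_1\leq\dots\leq t_n\leq1$, subject to the following conditions. We have $v_k=s_{\gamma_k}v_{k-1}=v_{k-1}+n_k\gamma_k$, with $\gamma_k\in\Phi$ and $n_k>0$. The curve
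$$\pi(t)=a+tv_0+\sum_k n_k\max(t-t_k,0)\,\gamma_k\qquad(0\leq t\leq1)$$
has {\it heights} $h_k=(\gamma_k,\pi(t_k))\geq0$, and $b=-\pi(1)$ lies in $W\mu$. The $k$-th {\it bend} is {\it degenerate} if $t_k\in\{0,1\}$ or $h_k=0$. A {\it path} is a weak path without degenerate bends.
\end{defin}

A degenerate bend can be deleted. When $h_k=0$, one does so by applying $s_{\gamma_k}$ to everything that follows it. With $c_k=t_kn_k$, we have
\begin{equation}\label{eq:c}
\sum_kc_k\gamma_k=a+b+v_n,\qquad h_k=\Big(\gamma_k,\,a-\sum_{j<k}c_j\gamma_j\Big)-c_k .
\end{equation}
For integral $\lambda$, the vectors $(c_k)$ and $(h_k)$ thus have the same denominator.

For rational weights, a path exists if and only if the triple is in the tensor cone. Indeed, the image of a path in the dominant chamber has velocities which decrease in the Bruhat order. The times can be chosen rational, and a multiple is then a dominant Lakshmibai--Seshadri (LS) path. Conversely, a dominant LS path is a weak path. So the assertion follows from Littelmann's tensor product rule \cite{Li}. In particular, if all the $\gamma_k$ lie in a subsystem $\Psi$, then $(a,b,v_n)$ is in the cone of $\Psi$.

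\subsection{Tight paths}

\begin{nota}
For a root $\alpha$, let $\var_\alpha(\pi)$ be the number of sign changes, zeros being ignored, in the sequence
\begin{equation}\label{eq:seq}
(\alpha,v_0),\ (\alpha,a),\ (\alpha,b),\ (\alpha,v_n).
\end{equation}
Put $\var(\pi)=\sum_{\alpha>0}\var_\alpha(\pi)$. We write $[x,y,\dots]$ for the Weyl chamber of $x+\varepsilon y+\cdots$, with increasing powers of a small $\varepsilon>0$. The number of walls between two chambers is ${\rm d}(A,B)$. Finally, $\ell(x,v)$ is the number of roots $\alpha$ with $(\alpha,x)>0>(\alpha,v)$.
\end{nota}

For dominant $x$ with stabilizer $W_x$, the number $\ell(x,w\nu)$ is the length of the shortest element of $W_xw$. So a bend of positive height at $x$ decreases $\ell(x,\cdot)$ by at least one.

\begin{lemma}\label{lem:var}
A path with $n$ bends satisfies $\var(\pi)\geq2N+n$; in particular $n\leq N$. Equality holds if and only if each bend decreases $\ell$ by exactly one, and each wall met for $0<t<1$ is met only once and is crossed.
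\end{lemma}

\begin{proof}
The path starts in the chamber $A=[a,v_0]$ and ends in $-B$, where $B=[b,v_n]$. Put $\ell(t)=\ell(\pi(t),\pi'(t))$. Then
$$\var(\pi)={\rm d}([v_0],A)+{\rm d}(A,B)+{\rm d}(B,[v_n])=2N+\ell(0^+)-\ell(1^-)-{\rm d}(A,-B).$$
Suppose that $x=\pi(t)$ lies on $N_x$ walls, with incoming and outgoing velocities $v_-$ and $v_+$. Then $\ell(t^-)=\ell(x,v_-)+N_x$ and $\ell(t^+)=\ell(x,v_+)$. It remains to note that $\sum N_x\geq{\rm d}(A,-B)$.
\end{proof}

We call a path {\it tight} if equality holds.

\begin{lemma}\label{lem:LS}
Let $\pi$ be a weak path for a triple of dominant weights. Assume that its heights are integers, and that it is a limit of tight paths with the same velocities. Then the triple is effective.
\end{lemma}

\begin{proof}
Take the image of a tight path in the dominant chamber. At a point $x$ where it breaks, we join the two velocities by a saturated chain in the Bruhat order. First descend by simple reflections of $W_x$ to the shortest element of the coset. Then follow the shortest elements of the cosets given by the successive bends. These steps are covers by Lemma~\ref{lem:var}. The height of each is that of the corresponding bend, because both reflections induce the same change of the vector $w^{-1}x$.

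Passing to a subsequence, we get a saturated chain for the image of $\pi$, all of whose heights are integers. By \eqref{eq:c} all the $c_k$ of this chain are integers, which is the LS condition. The lemma follows from \cite{Li}.
\end{proof}

\subsection{Vertices}

In the rest of this section we make the following assumption.
\begin{itemize}
\item[$(*)$] The system $\Phi$ is of type $E$. The triple $(\lambda,\mu,\nu)$ is admissible and not effective. For every proper subsystem, the admissible triples with a regular weight are effective.
\end{itemize}
By Lemma~\ref{lem:sub}, there is then no path and proper subsystem $\Psi$ with all $\gamma_k$ in $\Psi$ and $a+b+v_n\in\ZZ\Psi$. Take for $\Psi$ the set of roots in the span of the $\gamma_k$; then $\ZZ\Psi$ is the intersection of $Q$ with this span. We see that {\it the roots of every path span the whole space.}

\begin{defin}
A {\it vertex} is a path with exactly $r$ bends. Its {\it order} $m$ is the index in $Q$ of the lattice $\Lambda=\sum\ZZ\gamma_k$.
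\end{defin}

By \eqref{eq:c}, the $c_k$ and $h_k$ of a vertex lie in $\frac1m\ZZ$.

\begin{lemma}\label{lem:order}
For a vertex of order $m$, the subsystem $\Phi\cap\Lambda$ is conjugate to the one obtained by deleting a node of mark $m$, and it is not special. Hence $m\leq2$ in types $E_6$ and $E_7$, and $m\leq4$ in type $E_8$.
\end{lemma}

\begin{proof}
A character $\sigma$ of $Q/\Lambda$ is an element of $G$ whose centralizer has semisimple identity component. So it is conjugate to the exponential of a vertex of the fundamental alcove. The roots which it kills are obtained by deleting a node whose mark is the order of $\sigma$, and they generate $\ker\sigma$.

By the observation following $(*)$, no nontrivial $\sigma$ kills $a+b+v_n$. This element therefore generates $Q/\Lambda$. Taking $\sigma$ faithful gives the description of $\Phi\cap\Lambda$. It is not special by Proposition~\ref{prop:special}.
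\end{proof}

We will use the generalized lifting property of finite simply laced Weyl groups \cite{CS}: if $u<w$, there is a reflection $s$ such that $u\lessdot su\leq w$ and $u\leq sw\lessdot w$.

\begin{prop}\label{prop:vertex}
There is a tight vertex. Its order is at least $2$.
\end{prop}

\begin{proof}
The slice of the tensor cone with third weight $\nu$ is convex. It has interior points, for instance when $\lambda$ is deep in the chamber and $\mu=-w_0\lambda$. So we may first replace $(\lambda,\mu)$ by a nearby general rational point of this slice.

By Lemma~\ref{lem:var} and compactness, some path maximizes $J(\pi)=\int_0^1|\pi(t)|^2dt$. Replace its times by $t_k+\varepsilon\tau_k$, keeping their order. The first two derivatives of $J$ at $\varepsilon=0^+$ are
$$-2\sum_k\Big(n_k\tau_k\gamma_k,\int_{t_k}^1\pi\Big)\qquad\text{and}\qquad2\int_0^1|\partial_\varepsilon\pi|^2+2\sum_kn_kh_k\tau_k^2 .$$
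Call the set of all bends at a given time a {\it break}, and call $-\sum n_k\tau_k\gamma_k$, summed over a break, its {\it shift}. The endpoint is fixed when the shifts have sum zero. The first derivative depends linearly on the shifts alone, and the second is positive if $\tau\neq0$. Therefore there cannot be two nontrivial variations which fix the endpoint and have opposite shifts. This remains true if the two variations use different chains of bends of positive height inside a break.

Moving whole breaks, we deduce that their jumps $v_+-v_-$ are linearly independent. There are finitely many sequences of velocities, and $(\lambda,\mu)$ is general. So there are exactly $r$ breaks, and they occur at regular points.

Consider a break, and the Bruhat order defined by its chamber. The lifting property gives a reflection $s_\gamma$, with $\gamma$ positive, which is a cover at the beginning of one chain from $v_-$ to $v_+$ and at the end of another. Suppose that $v_+\neq s_\gamma v_-$. Advancing the first bend of the first chain gives the shift $\gamma$. Delaying the last bend of the second gives $-\gamma$. These shifts can be compensated by opposite motions of the $r$ breaks, which is a contradiction. So we may take each break to be a single bend, which is a cover.

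Suppose that a wall is crossed twice. For some root $\delta$, the function $(\delta,\pi)$ is then positive, negative and positive again. For small $\varepsilon>0$, reflect in the hyperplane $(\delta,\cdot)=\varepsilon$ the corresponding excursion below that level. This gives a path with the same endpoints and a larger $J$, which is again a contradiction. So our path is tight and has $r$ bends.

Now let the weights tend to the given ones. The limit has no degenerate bend, because every path has at least $r$ bends. The number $\var$ cannot increase in the limit, so we obtain a tight vertex. Its order is not $1$, by Lemma~\ref{lem:LS}.
\end{proof}

\subsection{Edges}

Fix a tight vertex $\pi$, of order $m\in\{2,3,4\}$. Let $p$ be the prime dividing $m$, and put $\Psi=\Phi\cap(\Lambda+pQ)$. Any root outside $\Psi$ generates $Q/\Lambda$. By Lemma~\ref{lem:order} and its proof, $\Psi$ is one of
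$$A_5+A_1\subset E_6;\qquad A_7,\ D_6+A_1\subset E_7;\qquad D_8,\ E_7+A_1,\ A_8,\ E_6+A_2\subset E_8 .$$

\begin{lemma}\label{lem:count}
For some root $\alpha\notin\Psi$, two consecutive nonzero terms of \eqref{eq:seq} are positive.
\end{lemma}

\begin{proof}
For a symmetric set $R$ of roots, let $N(R)$ be the number of its positive roots. Let $z_a(R)$ be the number of those orthogonal to $a$, and put $z=z_a+z_b$. Let $\Psi_i$ be the components of $\Psi$, with ranks $r_i$, and let $M=\Phi\setminus\Psi$.

The projection of $\pi$ to the span of $\Psi_i$ has $r_i$ bends. By Lemma~\ref{lem:var}, $\Psi_i$ contributes at least $2N(\Psi_i)+r_i$ to $\var(\pi)$. Since $\pi$ is tight, $M$ contributes at most $2N(M)$. Any set $R$ contributes at most $3N(R)-z(R)$. If the lemma fails, this bound is attained for $M$. Then
\begin{equation}\label{eq:count}
z(M)\geq N(M),\qquad z(\Psi_i)\leq N(\Psi_i)-r_i .
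\end{equation}
In particular $a$ and $b$ have nonzero projections on each component. We show that \eqref{eq:count} is impossible.

{\it Cases $A_7$, $D_8$, $A_8$.} An inner automorphism of order dividing $p$ of a semisimple Lie algebra has a fixed subalgebra of dimension at least $1/p$ times the number of roots \cite{Re}. Apply this to the system of roots orthogonal to $a$, whose rank is at most $r-1$. Do the same for $b$ and add. We get $z(M)-(p-1)z(\Psi)\leq p(r-1)$. The right side is $12$, $14$, $21$ respectively. By \eqref{eq:count}, the left side is at least $14$, $16$, $28$.

{\it Case $E_6+A_2$.} Up to sign, the roots in $M$ are the $81$ weights of $\CC^{27}\otimes\CC^3$. One of $a,b$, say $a$, is regular on $A_2$, so $z_a(M)\leq27$. The other is nonzero on both components, so $z_b(M)<54$. This contradicts \eqref{eq:count}.

{\it Cases $\Psi=\Psi_1+A_1$.} The roots in $M$ are the $\omega\pm\alpha_0/2$. Here $\alpha_0$ is a root of $A_1$, and $\omega$ runs over the weights of a minuscule module of dimension $20$, $32$ or $56$. At most one root in each such pair is orthogonal to $a$. So \eqref{eq:count} forces each of $a$ and $b$ to take only two values on the $\omega$. In the basis of simple roots, the difference between the highest and lowest $\omega$ is
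$$(1,2,3,2,1),\qquad(1,2,3,4,2,3)\qquad\text{or}\qquad(2,3,4,6,5,4,3).$$
A dominant vector which takes only two values is a multiple of a fundamental weight at a node with coefficient $1$. There is no such node for $E_7$. For $A_5$ we get $z(\Psi_1)=20>10$, and for $D_6$ we get $z(\Psi_1)=40>24$.
\end{proof}

\begin{lemma}\label{lem:open}
One can add to $\pi$ a degenerate bend, with a root outside $\Psi$, so that the resulting weak path $\pi_0$ satisfies $\var(\pi_0)\leq2N+r+1$. This bend is degenerate for only one of the three possible reasons.
\end{lemma}

\begin{proof}
For chambers $A,B$, let $S(A,B)$ be the set of roots positive on both. If it is not contained in $\Psi$, choose $\delta\in S(A,B)\setminus\Psi$ which is smallest at a fixed point of $A$. Then $\delta$ is not a sum of two elements of $S(A,B)$. Since $\Phi$ is simply laced, this gives ${\rm d}(A,s_\delta B)={\rm d}(A,B)+1$.

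Suppose first that this applies to $A=[a,v_0]$ and $B=[b,v_r]$. Then $(\delta,\pi)$ is positive near the start and negative near the end. Insert a bend with root $\delta$ at its first zero in $(0,1)$, and apply $s_\delta$ to what follows. We obtain
$$\var(\pi_0)\leq{\rm d}([v_0],A)+{\rm d}(A,s_\delta B)+{\rm d}(B,[v_r])=\var(\pi)+1 .$$

Otherwise, by Lemma~\ref{lem:count}, some root outside $\Psi$ is positive on $v_0$ and $a$, or on $b$ and $v_r$. These cases are exchanged by $\pi(t)\mapsto-\pi(1-t)$, so we treat the first. Put $A'=[a,b,v_r]$. We still have $\var(\pi)={\rm d}([v_0],A')+{\rm d}(A',B)+{\rm d}(B,[v_r])$. Choose $\delta$ as above in $S(A',[v_0])$. If $(\delta,a)$ were zero, $\delta$ would lie in $S(A,B)$. So $(\delta,a)>0$. Add the initial velocity $s_\delta v_0$, with a bend at time $0$. Again $\var$ increases by at most one.
\end{proof}

\begin{prop}\label{prop:edge}
There are a vertex, of some order $m'$, and numbers $u_0<u_1$ with $u_0\in\frac1m\ZZ$ and $u_1\in\frac1{m'}\ZZ$, which have the following property. If $[u_0,u_1]$ meets $\frac1d\ZZ$, then $(d\lambda,d\mu,d\nu)$ is effective.
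\end{prop}

\begin{proof}
We deform $\pi_0$, keeping its endpoints, its first and last velocities, and the number $r+1$ of bends.

{\it Step 1: a move of rank two.} Suppose that two consecutive bends of positive height, with velocities $v,v',v''$, occur at the same time, at a regular point. Their roots generate $A_1+A_1$ or $A_2$. For this subsystem, $v$ and $v''$ bound a Bruhat interval of length two. We may replace $v'$ by the other middle element, which lies on the other side of the chord $[v,v'']$.

The two old roots and the two new ones are bases of the same lattice. Relate the old and new coefficients $c_k$ by keeping $\sum c_k\gamma_k$ fixed for the pair. This is a unimodular change of coordinates. It identifies the hyperplanes $t_k=t_{k+1}$, and the two conditions $t_k\leq t_{k+1}$ become opposite half-spaces. The product of the two affine reflections is unchanged. The heights are the values of the roots at a fixed point of this product. So a root which occurs in both pairs keeps the same height function.

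{\it Step 2: the family.} For a fixed sequence of velocities and fixed $a,b$, the weak paths form a segment. Perturb the starting point and the times of $\pi_0$ so that the added bend stays degenerate and all other inequalities are strict. The pair $(a,b)$ then ranges over an open set, and we take it general.

At each end of a segment, exactly one inequality is now an equality. If it is $t_k=t_{k+1}$, the point $\pi(t_k)$ is regular, and we continue into another segment by Step 1. This operation is reversible and there are finitely many segments. Starting from the added degenerate bend, we therefore arrive at another end where a bend degenerates.

Let the perturbation tend to zero, along a sequence for which the list of segments is constant. We obtain a chain of segments, some possibly reduced to points, which starts at $\pi_0$. In each of them the roots generate $Q$. So the line of solutions $(c_k)$ of the first equation in \eqref{eq:c} has an affine coordinate $u$ for which the integral solutions are given by $u\in\ZZ$. By Step 1 these coordinates can be chosen compatibly, with $u$ increasing along the chain. Its initial value $u_0$ lies in $\frac1m\ZZ$.

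{\it Step 3: the family moves.} We follow the chain as long as $u=u_0$, and claim that the added bend persists, with the same root. If it is at time $0$ or $1$, it takes part in no move. Suppose that it has height zero, at the limit point $x$. Deleting it gives a vertex with the same endpoints and the same extreme velocities as $\pi$, hence a tight one. So $\ell(x,\cdot)$ drops by exactly one along any pair of bends at $x$ which contains the added one. After a move on this pair, the two new bends cannot both have positive height. The root of the added bend is the only one, up to sign, which vanishes at $x$ in their plane. This proves the claim.

No other bend is degenerate at $u_0$, since every path has at least $r$ bends. In the perturbed families, the time or the height of the added bend is a single affine function on all these segments, which leaves its degenerate value at the start. So the chain does not end at $u_0$, and it consists of paths for $u$ slightly larger than $u_0$.

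Let $u_1>u_0$ be the next value at which a bend degenerates. Deleting that bend gives a vertex, of some order $m'$, and $u_1\in\frac1{m'}\ZZ$ by \eqref{eq:c}. The number $\var$ is constant along the chain. By Lemmas~\ref{lem:open} and \ref{lem:var}, the paths with $u_0<u<u_1$ are tight. If $u\in[u_0,u_1]$ and $du\in\ZZ$, we dilate the corresponding weak path by $d$ and apply Lemma~\ref{lem:LS}.
\end{proof}

\section{Application to the tensor semigroup}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{th:A}]
We treat $E_6$ first, then $E_7$. The components of a proper subsystem are of type $A$, $D_4$, $D_5$, $D_6$ or $E_6$. So a counterexample satisfies $(*)$, by \cite{KT,KKM,Ki} and the case already treated. By Lemma~\ref{lem:order}, all vertices have order at most two. The interval of Proposition~\ref{prop:edge} has distinct ends in $\frac12\ZZ$, so it contains an integer. The triple is then effective, which is a contradiction.
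\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
We may assume that the triple is not effective. Then $(*)$ holds, by \cite{KT}, Theorem~\ref{th:A} and saturation in type $D$ \cite[Theorem 1.1]{OAI}. The effective triples form a semigroup, so it suffices to treat $d=2$ and $d=3$.

Suppose that $d$ divides the order of some vertex. The roots of this vertex lie in a subsystem $\Psi$ such that $\ZZ\Psi$ has index $d$ in $Q$. The triple $(da,db,dv_r)$ is admissible for $\Psi$, hence effective for $\Psi$ by $(*)$. Lemma~\ref{lem:sub} concludes.

Otherwise all the orders divide $d+1$, by Lemma~\ref{lem:order}. The interval of Proposition~\ref{prop:edge} then contains two consecutive points of $\frac1{d+1}\ZZ$. Up to an integer translation, they are $\frac j{d+1}$ and $\frac{j+1}{d+1}$ with $0\leq j\leq d$. The point $\frac jd$ lies between them, so $(d\lambda,d\mu,d\nu)$ is effective.
\end{proof}

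\begin{remark}
In type $E_8$, the proof of Theorem~\ref{th:A} gives $d=1$ unless there is a vertex of type $A_8$, $E_6+A_2$, $A_7+A_1$ or $D_5+A_3$. To extend Theorem~\ref{th:A} to $E_8$, it would suffice to prove Proposition~\ref{prop:special} for these four subsystems. We have not been able to do so.
\end{remark}

\end{document}
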